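# Exceptional isomorphisms for moduli of sheaves and quiver representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that integral topological $K$-theory and integral cohomology are isomorphic as rings for moduli of stable bundles on curves, for fine moduli of torsion-free sheaves on del Pezzo surfaces, and for fine moduli of representations of acyclic quivers. The same holds for complex cobordism, and hence for every complex oriented cohomology theory. The isomorphisms satisfy a Riemann–Roch formula without denominators. As applications, we lift the total Steenrod operations of these spaces to automorphisms of integral cohomology, and we extend the Lidskii formula from flow polytopes to quiver moduli.

## 1. Introduction

The subject of this paper is the integral ring structure of the $K$-theory and the cobordism of moduli spaces. The Chern character identifies $K^*(M)$ with $H^*(M)$ over $\mathbb Q$. Over $\mathbb Z$ the two rings can differ, already for a quadric threefold (Example 4.1). For certain varieties from matroid theory there is nevertheless a ring isomorphism over $\mathbb Z$, called *exceptional*. We ask whether moduli spaces of sheaves have one, and we answer this as follows. Let $\mathbb L=MU^*(\mathrm{pt})$.

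**Theorem A** (= Theorem 4.2). *Let $M$ be a nonempty moduli space of one of the following kinds, with no strictly semistable objects.*

1. *Stable representations of an acyclic quiver, with indivisible dimension vector.*
2. *Stable bundles of coprime rank and degree on a smooth projective curve of genus $g\ge2$.*
3. *Gieseker stable torsion-free sheaves of primitive class in $K^0(S)$, on a smooth projective surface $S$ with $p_g=0$ and $H_1(S,\mathbb Z)=0$, provided that $\mathrm{Ext}^2(E,F)=0$ for all $E,F\in M$.*
4. *Stable one-dimensional sheaves on $\mathbb P^2$ with coprime degree and Euler characteristic.*

*Then there is an isomorphism of graded $\mathbb L$-algebras*
$$\zeta\colon MU^*(M)\xrightarrow{\ \sim\ }H^*(M,\mathbb Z)\otimes\mathbb L .$$
*In particular, $K^*(M)\cong H^*(M,\mathbb Z)$ as $\mathbb Z/2$-graded rings.*

By Serre duality, the vanishing in (3) holds whenever the polarization $H$ satisfies $K_S\cdot H<0$. It also holds for all Hilbert schemes of points $S^{[n]}$, even when $S$ is of general type.

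The isomorphism is explicit and computes push-forwards. We state the $K$-theoretic version using the classes $\mathcal N$ and $\mathcal W$ of Section 1.2.

**Theorem B** (= Corollary 4.4). *In cases (1), (3) and (4), there is a class $s\in H^{\ge4}(M,\mathbb Z)$ such that*
$$\zeta\Big(\sum_k y^k\Lambda^k\mathcal U^\vee\Big)=\prod_i\big(1+y(1-s-z_i)\big)$$
*for every tautological class $\mathcal U$ with Chern roots $z_i$. For every $x\in K^0(M)$,*
$$\chi(M,x)=\int_M\zeta\big(x\cdot\det\mathcal W\cdot\mathcal N^{-1}\big).$$

### 1.1. History

**Exceptional isomorphisms.** Berget, Eur, Spink and Tseng [BEST] found an integral isomorphism between the $K$-ring and the Chow ring of the permutohedral variety, together with a Riemann–Roch formula. Analogues were obtained for stellahedral varieties [EHL], and for wonderful varieties and $\overline M_{0,n}$ [LLPP]. Gandhi and Partida [GP] studied the algebraic cobordism rings of wonderful varieties and matroids. In all these examples the cohomology is generated by divisors and has a simple presentation. The spaces in Theorem A generally have generators of higher degree, and in case (2) of odd degree. Our proof uses no presentation.

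For Hilbert schemes there is a numerical relation between Euler characteristics of line bundles and integrals of Chern classes. This is the Segre–Verlinde correspondence, conjectured in [Jo, MOP] and proved in [GM]. Theorem B is a relation of this type for the entire $K$-ring.

**Virasoro constraints.** The main external input is a family of linear relations among tautological integrals. They were proved by Bojko, Lim and Moreira [BLM] in cases (2) and (3), by Bojko [Bo] and Lim–Moreira [LM] for quivers, and in [LM] for all semistable sheaves on $\mathbb P^2$. The fact that Virasoro derivations preserve tautological relations over $\mathbb Q$ appears in [LM].

### 1.2. Tautological classes

Each $M$ in Theorem A is smooth and projective and has a universal object $\mathbb G$; for sheaves see [HL, Theorem 4.6.5]. We put $m=\dim M$.

For a quiver, let $\mathcal U_a$ be the universal bundle at the vertex $a$. For sheaves on $X$, choose a basis $\{E_a\}$ of $K^0(X)$ and put $\mathcal U_a=R\pi_*(\mathbb G\otimes E_a)$, where $\pi\colon M\times X\to M$ is the projection. A *tautological class* is an integral combination of the $\mathcal U_a$ in $K^0(M)$.

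The ranks $r_a$ of the $\mathcal U_a$ have greatest common divisor one. Fix a tautological class $\mathcal N$ of rank one. After twisting $\mathbb G$ by $(\det\mathcal N)^{-1}$, we may assume that
$$c_1(\mathcal N)=0 .$$
Finally, put $\mathcal W=R\mathcal Hom_\pi(\mathbb G,F)^\vee$, where $F$ is a fixed object of $M$.

### 1.3. Proof of Theorem A and other results

The Chern–Dold character sends a cobordism Chern root to $e(z)$, where $z$ is the ordinary Chern root and $e$ is the exponential of the universal formal group law. One would like to remove the denominators by substituting $e^{-1}(z)$ for $z$ in all tautological classes. This substitution does not respect the relations in $H^*(M)$.

In Section 3 we show that it does respect them after a translation $z\mapsto z+s$ by a uniquely determined nilpotent class. The proof integrates the Virasoro constraints along a path of coordinates. It is modelled on the transformation law of primary fields [FB, Chapter 6]. In Section 4 we show that the resulting automorphism carries one integral lattice onto the other.

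Section 5 contains two applications.

**Theorem C** (= Theorem 5.1). *For $M$ as in Theorem A and every prime $p$, the total Steenrod operation on $H^*(M,\mathbb F_p)$ lifts to a ring automorphism of $H^*(M,\mathbb Z)$.*

**Theorem D** (= Theorem 5.2). *In case (1), let $d$ be the dimension vector and put $w_a=d_a-\sum_{a\to b}d_b$, where the sum is over arrows leaving $a$. If $\sum_a k_ad_a=0$, then*
$$\chi\Big(M,\bigotimes_a(\det\mathcal U_a)^{k_a}\Big)=\int_M\prod_a c(\mathcal U_a^\vee)^{-k_a-w_a}.$$

### 1.4. Notation and conventions

Varieties are complex and $K$-theory is topological. Sums and products over Chern roots are extended to virtual bundles additively and multiplicatively. The letter $A$ denotes a commutative $\mathbb Q$-algebra, and $H_A=H^*(M,\mathbb Q)\otimes A$.

### 1.5. Future directions

The question treated here is not, to our knowledge, recorded as a named conjecture, and two natural cases remain open. For bundles of rank $r$ with fixed determinant, we obtain the isomorphism only after inverting $r$ (Corollary 4.6). We prove nothing for surfaces with $p_g>0$, and in particular nothing for Hilbert schemes of K3 surfaces.

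## 2. Descendents and Virasoro constraints

This section puts the four cases in a common form.

### 2.1. Odd classes

Let $\mathcal V\in K^0(M\times S^1)$, and let $\sigma$ generate $H^1(S^1,\mathbb Z)$. Define $\omega_i\in H^{2i+1}(M,\mathbb Q)$ by
$$i!\,\mathrm{ch}_{i+1}(\mathcal V)=i!\,\mathrm{ch}_{i+1}(\mathcal V|_M)+\omega_i\sigma .$$
For $f=\sum f_iz^i$, write $\omega[f]=\sum f_i\omega_i$.

The coefficient of $\sigma$ in the sum of $f$ over the Chern roots of $\mathcal V$ is $\omega[f']$. Apply this to $f=\log h$, where $h\in1+zA[[z]]$. Since $\sigma^2=0$, we get
$$\prod_{\mathcal V}h(z_j)=\prod_{\mathcal V|_M}h(z_j)\cdot\big(1+\omega[h'/h]\,\sigma\big).\tag{2.1}$$
In particular,
$$c_t(\mathcal V)=c_t(\mathcal V|_M)\Big(1+\sum_{i\ge0}(-1)^it^{i+1}\omega_i\sigma\Big),\tag{2.2}$$
so the classes $\omega_i$ are integral.

### 2.2. The descendent algebra

Fix the following data:

- a finite set $I=I_0\sqcup I_+\sqcup I_-$, with $\epsilon_a=0,1,-1$ on the three parts;
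- integers $r_a$ for $a\in I_0$;
- a rational matrix $(\chi_{ab})$ whose entries vanish unless $\epsilon_a+\epsilon_b=0$.

**Definition 2.1.** Let $\mathbb D$ be the free graded-commutative $\mathbb Q$-algebra on symbols $p_i^a$ of degree $2i+\epsilon_a$, for all $i\ge0$ for which this degree is positive. Put $p_0^a=r_a$ for $a\in I_0$ and $p_0^a=0$ for $a\in I_-$.

For power series $f=\sum f_iz^i$ and $k=\sum k_{ij}z^iw^j$, set
$$p^a[f]=\sum_if_i\,p_i^a,\qquad \langle k\rangle=\sum_{a,b,i,j}\chi_{ab}\,k_{ij}\,p_i^ap_j^b .$$
These expressions lie in the completion by degree, with coefficients extended as needed.

For a power series $v(z)$, let $R_v$ be the even derivation with $R_v\,p^a[f]=p^a[vf']$. Put
$$L_v=R_v+\Big\langle\frac{v(w)-v(z)}{w-z}\Big\rangle,$$
where the second term acts by multiplication. We abbreviate $L_{z^{k+1}}$ to $\mathsf L_k$ for $k\geq-1$, and write $\partial=\mathsf L_{-1}$. Thus $\partial$ is the derivation $p^a[f]\mapsto p^a[f']$.

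### 2.3. The geometric input

**Proposition 2.2.** *For each $M$ in Theorem A there are data as above, with $I_0$ indexing the classes $\mathcal U_a$, and there are classes $\mathcal V_a\in K^0(M\times S^1)$ for $a\in I_\pm$, such that the following holds. Define $\xi\colon\mathbb D\to H^*(M,\mathbb Q)$ by*
$$\xi(p^a_i)=i!\,\mathrm{ch}_i(\mathcal U_a)\ \ (a\in I_0),\qquad \xi(p^a[f])=\begin{cases}\omega^a[f]&a\in I_+,\\ \omega^a[f']&a\in I_-,\end{cases}$$
*and put $\lambda=\int_M\circ\,\xi$. Then:*

**(V1)** *$H^*(M,\mathbb Z)$ is torsion-free and is generated as a ring by the $c_i(\mathcal U_a)$ and the $\omega_i^a$.*

**(V2)** *$\mathrm{ch}(T_M)=1-\xi\langle \exp(w-z)\rangle$.*

**(V3)** *For every $D\in\mathbb D$,*
$$\sum_{j\ge-1}\frac{(-1)^j}{(j+1)!}\,\lambda\big(\mathsf L_j\,\partial^{j+1}D\big)=0 .$$

*In cases (1), (3) and (4), the sets $I_\pm$ are empty, the $\chi_{ab}$ are integers, and $\mathcal W=\sum\chi_{ab}r_b\,\mathcal U_a$.*

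*Proof.* **Quivers.** Let $(\chi_{ab})$ be the Euler matrix. Then (V1) is a theorem of King and Walter [KW]. Property (V2) follows from
$$T_M=\mathcal O-\sum\chi_{ab}\,\mathcal U_a^\vee\otimes\mathcal U_b .$$
Property (V3) is the Virasoro theorem for quivers [Bo, LM].

**Sheaves: (V2) and (V3).** For $\gamma\in H^{p,q}(X)$, the descendents of [BLM] are
$$\mathrm{ch}^H_i(\gamma)=\pi_*\big(\mathrm{ch}_{i+\dim X-p}(\mathbb G)\,\gamma\big).$$
Put $\gamma_a=\mathrm{ch}(E_a)\,\mathrm{td}(X)$ for $a\in I_0$. For a curve, let $I_+$ and $I_-$ index bases $\{\gamma_a\}$ of $H^{0,1}$ and $H^{1,0}$, and use complex coefficients for the moment. Let $p_i^a$ correspond to $i!\,\mathrm{ch}_i^H(\gamma_a)$. For $a\in I_0$ this equals $i!\,\mathrm{ch}_i(\mathcal U_a)$, by Grothendieck–Riemann–Roch.

Define $\sum\chi_{ab}\gamma_a\otimes\gamma_b$ by multiplying each Künneth term of $\Delta_*\mathrm{td}(X)$ by $(-1)^{\dim X-p}$, where $(p,q)$ is the type of its first factor. Then (V2) is Grothendieck–Riemann–Roch for $T_M=\mathcal O-R\mathcal Hom_\pi(\mathbb G,\mathbb G)$. The operators $\mathsf L_k$ are those of [BLM, Section 2.3]. Hence (V3) is [BLM, Theorem A] in cases (2) and (3), and it is the theorem of [LM] for $\mathbb P^2$ in case (4).

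For a curve $C$ we must pass to integral odd classes. The normalized universal bundle exists locally in families of curves. Therefore integrals of products of the classes $\pi_*(\mathrm{ch}_i(\mathbb G)\gamma)$ are invariant under the monodromy group $\mathrm{Sp}_{2g}(\mathbb Z)$. By Zariski density they are invariant under $\mathrm{Sp}_{2g}(\mathbb C)$.

This group fixes $\Delta_*\mathrm{td}(C)$ and acts transitively on pairs of complementary Lagrangian subspaces of $H^1(C,\mathbb C)$. So (V2) and (V3) remain true when $I_+$ and $I_-$ index the two halves of a symplectic basis of $H^1(C,\mathbb Z)$, formally assigned the types $(0,1)$ and $(1,0)$. Let $\mathcal V_a$ be the pullback of $\mathbb G$ along a loop in $C$ Poincaré dual to $\gamma_a$. Then $i!\,\mathrm{ch}^H_i(\gamma_a)$ equals $\omega^a_i$ for $a\in I_+$ and $i\,\omega^a_{i-1}$ for $a\in I_-$, as required.

**Sheaves: (V1).** For curves, Atiyah and Bott [AB, Section 9] proved that $H^*(M,\mathbb Z)$ is torsion-free. They also proved that it is generated by the Chern classes of $\mathbb G|_{M\times\mathrm{pt}}$ and $R\pi_*\mathbb G$, together with the odd Künneth components of $c(\mathbb G)$. Now use (2.2).

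For surfaces we recall the argument of [ES, Be, Ma]. The group $K^*(S)$ is free and even, and the pairing $\chi(E\otimes E')$ on it is unimodular. If $\{E^a\}$ is the dual basis, then $\mathbb G=\sum\mathcal U_a\boxtimes E^a$ and $\chi_{ab}=\chi(E^a,E^b)$. This gives the formula for $\mathcal W$.

Since $\mathrm{Ext}^2$ vanishes on $M\times M$, Porteous' formula gives
$$[\Delta_M]=c_m\Big(-\sum\chi_{ab}\,\mathcal U_a^\vee\boxtimes\mathcal U_b\Big)=\sum_jx_j\otimes y_j ,$$
where $x_j$ and $y_j$ are integral polynomials in the $c_i(\mathcal U_a)$. Every $x\in H^*(M,\mathbb Z)$ therefore equals $\sum_j(\int_Mxx_j)\,y_j$. This proves both generation and the absence of torsion. ∎

### 2.4. Normalization

Let $n_i$ be the combination of the $p_i^a$ corresponding to $\mathcal N$, and define $n[f]$ likewise. Then $n_0=1$ and $\xi(n_1)=0$. The following reformulation of (V3) is in [BLM, Section 2.5]. We give a proof that covers all four cases.

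**Lemma 2.3.** *For every power series $v$ and every $D\in\mathbb D$,*
$$\lambda(L_vD)=\lambda\big(\partial(n[v]\,D)\big).$$

*Proof.* Put $\mathsf L'_k=\mathsf L_k-\partial\circ n_{k+1}$. We must show that $\lambda\circ\mathsf L'_k=0$.

Both $\mathsf L_k$ and $\partial\circ n_{k+1}$ have commutator $n_{k+1}$ with multiplication by $n_1$. Hence $\mathsf L'_k$ commutes with $n_1$, and $\lambda\circ\mathsf L'_k$ vanishes on the ideal $(n_1)$. Modulo this ideal, $D$ is congruent to
$$D_0=\sum_i\frac{(-n_1)^i}{i!}\,\partial^iD ,$$
and $\partial D_0=0$.

We have $\partial\circ n_{j+1}=(j+1)n_j+n_{j+1}\partial$. It follows by telescoping that the sum in (V3) is unchanged when each $\mathsf L_j$ is replaced by $\mathsf L'_j$. Apply the modified sum to $n_1^{k+1}D_0$. The element $\partial^{j+1}(n_1^{k+1}D_0)$ vanishes for $j>k$ and lies in $(n_1)$ for $j<k$. The remaining term gives $\lambda(\mathsf L'_kD_0)=0$. ∎

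## 3. Change of coordinate

From now on we omit $\xi$ in formulas that take place in cohomology. In such formulas, $p^a[f]$ and $\langle k\rangle$ are extended linearly to series with coefficients in even cohomology.

**Lemma 3.1.** *Let $\mathfrak n$ be a nilpotent ideal of a commutative ring $B$. Let $G\in B[[s]]$ satisfy $G(0)\in\mathfrak n$ and $G'(0)\in1+\mathfrak n$. Then $G$ has a unique root $s_0\in\mathfrak n$, and $G$ is $s-s_0$ times a unit. For every power series $P$ with coefficients in a $B$-module,*
$$\operatorname{Res}_s\frac PG\,ds=\frac{P(s_0)}{G'(s_0)} .$$

*Proof.* The map $x\mapsto x-G(x)$ is a contraction of $\mathfrak n$ for the $\mathfrak n$-adic filtration, so it has a unique fixed point $s_0$. The series $(G(s)-G(s_0))/(s-s_0)$ has constant term in $1+\mathfrak n$, so it is a unit. The residue formula follows from $(s-s_0)^{-1}=\sum_j s_0^js^{-j-1}$. ∎

Let $\varphi\in z+z^2A[[z]]$. By Lemma 3.1 there is a unique even class $s=s_\varphi\in H_A^{>0}$ such that
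$$n[\varphi(z+s)]=0 .\tag{3.1}$$
It is a unit multiple of $n[\varphi]$. Since $c_1(\mathcal N)=0$, it lies in $H_A^{\ge4}$.

**Theorem 3.2.** *There is a unique $A$-algebra automorphism $Z_\varphi$ of $H_A$ such that*
$$Z_\varphi\big(p^a[f]\big)=p^a\big[f(\varphi(z+s_\varphi))\big]$$
*for all $a$ and $f$. It induces the identity on the associated graded of the degree filtration. Moreover, $\int_Mx=\int_MZ_\varphi(x)\,J_\varphi$ for all $x\in H_A$, where*
$$J_\varphi=\frac1{n[\varphi'(z+s_\varphi)]}\,\exp\Big\langle\log\frac{\varphi(w+s_\varphi)-\varphi(z+s_\varphi)}{w-z}\Big\rangle .$$

*Proof.* We first prove the integration formula on the free algebra $\mathbb D$. Then we deduce that the substitution descends to cohomology.

*Step 1: a path of coordinates.* Let $\tau$ and $s$ be formal variables, and let a dot denote $d/d\tau$. Put
$$\varphi_\tau=z+\tau(\varphi-z),\qquad\Phi(z)=\varphi_\tau(z+s),\qquad V=\dot\Phi/\Phi',\qquad Q=\frac{\Phi(w)-\Phi(z)}{w-z}.$$
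We work in the ring
$$\mathcal B=\varprojlim_N\big((\mathbb D/\mathbb D^{>N})\otimes A[\tau]\big)((s)).$$
Since $\mathsf L_k$ has degree $2k\geq-2$, the operator $L_V$ acts on $\mathcal B$. The functional $\lambda$ extends to a map $\mathcal B\to A[\tau]((s))$. Lemma 2.3 holds on $\mathcal B$, coefficient by coefficient.

For $D\in\mathbb D\otimes A$, let $\Phi^*D$ be obtained by the substitution $p^a[f]\mapsto p^a[f\circ\Phi]$. Modulo descendents of positive degree, $n[\Phi]$ equals $\varphi_\tau(s)$. So $n[\Phi]$ is invertible in $\mathcal B$, and we can define
$$F=\frac{\Phi^*D\cdot\exp\langle\log Q\rangle}{n[\Phi]}\in\mathcal B .$$

*Step 2: the residue is constant.* We claim that $\dot F=L_VF$. The derivations $d/d\tau$ and $R_V$ agree on each $p^a[f\circ\Phi]$, because $\dot\Phi=V\Phi'$. They therefore agree on $\Phi^*D/n[\Phi]$. For the remaining factor,
$$\frac d{d\tau}\log Q=\frac{V(w)\Phi'(w)-V(z)\Phi'(z)}{\Phi(w)-\Phi(z)}=\big(V(z)\partial_z+V(w)\partial_w\big)\log Q+\frac{V(w)-V(z)}{w-z}.$$
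Applying $\langle\,\cdot\,\rangle$ proves the claim.

The series $\Phi$, $V$ and $Q$ depend on $z,w,s$ only through $z+s$ and $w+s$. Hence $\partial$ acts on $n[V]F$ as $d/ds$. By Lemma 2.3,
$$\frac d{d\tau}\lambda(F)=\lambda(L_VF)=\lambda\big(\partial(n[V]F)\big)=\frac d{ds}\lambda\big(n[V]F\big).$$
A derivative has no residue. So the polynomial $\operatorname{Res}_s\lambda(F)\,ds\in A[\tau]$ is constant.

At $\tau=0$ we have $Q=1$ and $\xi(n[\Phi])=s$, so the residue is $\lambda(D)$. At $\tau=1$ we compute it by Lemma 3.1. Let $\Xi\colon\mathbb D\otimes A\to H_A$ be the homomorphism $p^a[f]\mapsto p^a[f(\varphi(z+s_\varphi))]$. We obtain
$$\int_M\xi(D)=\int_M\Xi(D)\,J_\varphi .\tag{3.2}$$

*Step 3: descent.* The map $\xi$ is surjective by (V1). For homogeneous $D$, the class $\Xi(D)$ equals $\xi(D)$ plus terms of higher degree, because $s_\varphi\in H_A^{\ge4}$. So $\Xi$ is surjective too.

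By Poincaré duality, $\xi(D)=0$ if and only if $\int_M\xi(DD')=0$ for all $D'$. By (3.2), this says that $\int_M\Xi(D)\Xi(D')J_\varphi=0$ for all $D'$. Since $J_\varphi$ is a unit, this is equivalent to $\Xi(D)=0$.

Thus $\xi$ and $\Xi$ have the same kernel, and $\Xi=Z_\varphi\circ\xi$ for a unique automorphism $Z_\varphi$. ∎

## 4. Cobordism and K-theory

We begin with an example showing that Theorem A is not a formal consequence of the absence of torsion.

**Example 4.1.** Let $Y$ be a smooth quadric threefold, and let $h,l,\mathrm{pt}$ be the classes of a hyperplane section, a line and a point. In cohomology $h^2=2l$, so every nilpotent element of $H^*(Y,\mathbb Z)/2$ has square zero. In $K$-theory, the corresponding structure sheaves satisfy $h^2=2l-\mathrm{pt}$, which is nonzero modulo $2$. The two rings are therefore not isomorphic.

### 4.1. The integral isomorphism

We use the following standard facts [Ad, CF]. Let $e$ and $\ell$ be the exponential and the logarithm of the universal formal group law. Their coefficients lie in $A=\mathbb L\otimes\mathbb Q$, and
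$$\ell'(z)=\sum_{n\ge0}[\mathbb P^n]z^n\in\mathbb L[[z]]^\times .$$
The Chern–Dold character $\mathrm{ch}\colon MU^*(M)\to H_A$ is a homomorphism of graded $\mathbb L$-algebras. It sends $c_1^{MU}(L)$ to $e(c_1(L))$ for every line bundle $L$.

Since $H^*(M,\mathbb Z)$ is torsion-free, the $\mathbb L$-module $MU^*(M)$ is free and $\mathrm{ch}$ is injective. The reduction of $MU^*(M)$ modulo $\mathbb L^{<0}$ is $H^*(M,\mathbb Z)$. For every commutative complex oriented theory $E$, we have $E^*(M)=MU^*(M)\otimes_{\mathbb L}E^*$.

**Theorem 4.2.** *The map $\zeta=Z_\ell\circ\mathrm{ch}$ is an isomorphism of graded $\mathbb L$-algebras from $MU^*(M)$ onto*
$$H_{\mathbb L}:=H^*(M,\mathbb Z)\otimes\mathbb L\subset H_A .$$
*Consequently, $E^*(M)\cong H^*(M,\mathbb Z)\otimes E^*$ for every commutative complex oriented theory $E$.*

*Proof.* The map $\zeta$ is an injective algebra homomorphism. It preserves total degree, since $\ell(z)$ and $s=s_\ell$ are homogeneous of total degree $2$. We must determine its image.

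*The translation is integral.* Equation (3.1) is equivalent to $G(s)=0$, where
$$G(s)=e\big(n[\ell(z+s)]\big).$$
Write $\mathcal N$ as a difference of two vector bundles, with Chern roots $z_i$ and $z'_j$. Then $G(s)$ is the formal group sum of the $z_i+s$ and the formal inverses of the $z'_j+s$. This series has coefficients in $\mathbb L$ and is symmetric in each set of roots. Hence $G\in H_{\mathbb L}[[s]]$.

Modulo cohomology of positive degree we have $G(s)=e(\ell(s))=s$, because $\mathcal N$ has rank one. Lemma 3.1, applied in the even part of $H_{\mathbb L}$, shows that $s\in H_{\mathbb L}$. By degree, $s\equiv0$ modulo $\mathbb L^{<0}$.

*Even generators.* We have $\mathrm{ch}\,c_t^{MU}(\mathcal U_a)=\exp p^a[\log(1+te(z))]$. Therefore
$$\zeta\big(c_t^{MU}(\mathcal U_a)\big)=\exp p^a\big[\log(1+t(z+s))\big]=\sum_ic_i(\mathcal U_a)\,t^i(1+ts)^{r_a-i}.$$
All coefficients lie in $H_{\mathbb L}$.

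*Odd generators.* Define $o_i^a\in MU^{2i+1}(M)$ by the cobordism version of (2.2):
$$c^{MU}_t(\mathcal V_a)=c^{MU}_t(\mathcal V_a|_M)\Big(1+\sum_i(-1)^it^{i+1}o^a_i\sigma\Big).$$
Formula (2.1) with $h=1+te(z)$ gives $\mathrm{ch}(o_i^a)=\omega^a[e^ie']$, where $e^i$ means $e(z)^i$. This equals $p^a[e^ie']$ for $a\in I_+$, and it equals $p^a[e^{i+1}]/(i+1)$ for $a\in I_-$. Using $e'\circ\ell=1/\ell'$, we find
$$\zeta(o_i^a)=\begin{cases}\omega^a\big[(z+s)^i/\ell'(z+s)\big]&a\in I_+,\\[2pt] \omega^a\big[(z+s)^i\big]&a\in I_-.\end{cases}$$
Both expressions lie in $H_{\mathbb L}$, since $\ell'$ is a unit of $\mathbb L[[z]]$.

*Conclusion.* Modulo $\mathbb L^{<0}$, the classes $c_i^{MU}(\mathcal U_a)$ and $o^a_i$ reduce to the generators in (V1). All modules involved are bounded above in degree. By the graded Nakayama lemma, these classes generate the $\mathbb L$-algebra $MU^*(M)$. So the image of $\zeta$ is contained in $H_{\mathbb L}$.

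Their images under $\zeta$ also reduce to the generators in (V1). By the same lemma, these images generate $H_{\mathbb L}$. ∎

### 4.2. Riemann–Roch

Let $w-_Fz=e(\ell(w)-\ell(z))$ be the formal group difference, and put
$$u(z,w)=\frac{w-_Fz}{w-z}\in\mathbb L[[z,w]]^\times .$$

**Theorem 4.3.** *The push-forward of $x\in MU^*(M)$ to a point equals $\int_M\zeta(x)\,\Theta$, where*
$$\Theta=\frac{\exp\langle\log u(z+s,w+s)\rangle}{n[\ell'(z+s)]}.$$
*The class $\Theta$ is a unit of $H_{\mathbb L}$.*

*Proof.* By the usual Riemann–Roch theorem, the push-forward is $\int_M\mathrm{ch}(x)\prod_j t_j/e(t_j)$, where the $t_j$ are the Chern roots of $T_M$. By (V2),
$$\prod_j\frac{t_j}{e(t_j)}=\exp\Big\langle\log\frac{e(w-z)}{w-z}\Big\rangle .$$
The automorphism $Z_\ell$ sends this class to
$$\exp\Big\langle\log\frac{(w+s)-_F(z+s)}{\ell(w+s)-\ell(z+s)}\Big\rangle .$$
The product of this class with $J_\ell$ is $\Theta$, so the formula follows from Theorem 3.2.

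By Theorem 4.2, $\int_My\,\Theta\in\mathbb L$ for all $y\in H_{\mathbb L}$. Integral Poincaré duality gives $\Theta\in H_{\mathbb L}$. Its component in cohomological degree zero is $1$, so it is a unit. ∎

**Corollary 4.4.** *Theorem B holds, where $s$ is the unique class of positive degree with $\prod_{\mathcal N}(1-s-z_i)=1$.*

*Proof.* Specialize along the Todd genus $\mathbb L\to\mathbb Z$. Then $\mathrm{ch}$ becomes the Chern character, and
$$e(z)=1-\exp(-z),\qquad\ell(z)=-\log(1-z),\qquad u(z,w)=\ell'(z)=\frac1{1-z}.$$
Equation (3.1) becomes the stated equation for $s$. The substitution $z\mapsto\ell(z+s)$ sends $\exp(-z)$ to $1-s-z$. This gives the formula for exterior powers, and it gives $\zeta(\mathcal N)=n[\ell'(z+s)]$.

Since $u$ does not depend on $w$, and $I_\pm=\emptyset$,
$$\exp\langle\log u(z+s,w+s)\rangle=\exp\sum_{a,b}\chi_{ab}\,r_b\,p^a[\ell(z+s)]=\zeta(\det\mathcal W).$$
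Thus $\Theta=\zeta(\det\mathcal W\cdot\mathcal N^{-1})$. ∎

**Example 4.5.** The translation is needed already for $M=(\mathbb P^2)^{[1]}=\mathbb P^2$. Here $\mathbb G$ is the ideal sheaf of the diagonal, and $-\mathcal O(-1)$ and $-\mathcal O(-2)$ are tautological. Take $\mathcal N=\mathcal O-\mathcal O_{\mathrm{pt}}$. Then $s=h^2$, and
$$\zeta(\mathcal O(1))=1+h-s,\qquad\zeta(\mathcal O(2))=1+2h-s .$$
The second class is the square of the first exactly because $s=h^2$. We also have $\det\mathcal W=\mathcal O(3)$ and $\zeta(\mathcal N)=1-h^2$. Theorem B reads
$$\chi(\mathcal O(k))=\int_{\mathbb P^2}\frac{(1+h-h^2)^{k+3}}{1-h^2}=\binom{k+2}2 .$$

### 4.3. Fixed determinant

**Corollary 4.6.** *In case (2), let $N\subset M$ be the moduli space of bundles of rank $r$ with fixed determinant. Then $MU^*(N)[1/r]\cong H^*(N,\mathbb Z)\otimes\mathbb L[1/r]$ as graded $\mathbb L$-algebras.*

*Proof.* By [AB, Section 9], $H^*(N,\mathbb Z)$ is torsion-free and the $r$-torsion of $\mathrm{Pic}^0(C)$ acts trivially on it. The covering $N\times\mathrm{Pic}^0(C)\to M$ therefore induces an isomorphism on cohomology with coefficients in $\mathbb Z[1/r]$. With these coefficients, restriction from $M$ to $N$ has a ring section.

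Compose this section with $\zeta^{-1}$ and with restriction to $MU^*(N)[1/r]$. The result is an algebra homomorphism between finitely generated free graded $\mathbb L[1/r]$-modules. It is the identity modulo $\mathbb L^{<0}$, so it is an isomorphism. ∎

## 5. Applications

### 5.1. Steenrod operations

Let $\mathcal P$ denote the total Steenrod power at a prime $p$, or the total square if $p=2$.

**Theorem 5.1.** *For $\varphi=z+z^p$, the map $Z_\varphi$ restricts to a ring automorphism of $H^*(M,\mathbb Z)$. Its reduction modulo $p$ is $\mathcal P$.*

*Proof.* Power sums of Chern roots are integral classes, so (3.1) has integral coefficients. By Lemma 3.1, $s=s_\varphi$ is integral.

Put $\Phi=\varphi(z+s)$. Then $Z_\varphi$ sends $c_t(\mathcal U_a)$ to $\prod_j(1+t\Phi(z_j))$. It sends $\omega_i^a$ to $\omega^a[\Phi^i]$ for $a\in I_+$, and to $\omega^a[\Phi^i\Phi']$ for $a\in I_-$. All these classes are integral. By (V1), $Z_\varphi$ preserves $H^*(M,\mathbb Z)$. Since it is unipotent, it is an automorphism of this lattice.

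Modulo $p$ we have $n[\varphi]\equiv c_1(\mathcal N)+c_1(\mathcal N)^p=0$. The uniqueness in Lemma 3.1 gives $s\equiv0$.

The operation $\mathcal P$ acts on Chern roots by $\varphi$, so it agrees with $Z_\varphi$ on the $c_i(\mathcal U_a)$. It fixes $\sigma$, so (2.1) and (2.2) give $\mathcal P(\omega_i^a)=\omega^a[\varphi^i\varphi']$. Since $\varphi'\equiv1$ modulo $p$, the two maps also agree on the odd generators. ∎

### 5.2. The Lidskii formula for quiver moduli

**Theorem 5.2.** *In case (1), let $\mathcal U$ be a tautological class of rank zero. Then*
$$\chi(M,\det\mathcal U)=\int_Mc_m(-\mathcal U^\vee-\mathcal W^\vee).$$

Since $\mathcal W=\sum_aw_a\,\mathcal U_a$, this is Theorem D.

*Proof.* For a tautological class $\mathcal Y$ of rank $r$, put
$$P_{\mathcal Y}(t)=\prod_j(t-z_j)=\sum_ic_i(\mathcal Y^\vee)\,t^{r-i}.$$
Take $\mathcal Y=-\mathcal U-\mathcal W$. By (V2) its rank is $m-1$.

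Let $t_0=1-s$. Corollary 4.4 gives
$$P_{\mathcal N}(t_0)=1,\qquad\zeta(\mathcal N)=P'_{\mathcal N}(t_0),\qquad\zeta(\det\mathcal U\cdot\det\mathcal W)=P_{\mathcal Y}(t_0).$$
By Theorem B and Lemma 3.1,
$$\chi(M,\det\mathcal U)=\operatorname{Res}_{t=1}\rho(t)\,dt,\qquad\text{where}\quad\rho(t)=\int_M\frac{P_{\mathcal Y}(t)}{P_{\mathcal N}(t)-1}.$$
The class $P_{\mathcal N}(t)-t$ is nilpotent. Hence $\rho$ is a rational function whose finite poles lie in $\{0,1\}$.

By homogeneity, $\int_MP_{\mathcal Y}P_{\mathcal N}^{\,j}$ is a constant multiple of $t^{j-1}$ for every $j\in\mathbb Z$. At infinity we expand $(P_{\mathcal N}-1)^{-1}=\sum_{j<0}P_{\mathcal N}^{\,j}$, so the residue there is zero. At $t=0$ we expand it as $-\sum_{j\ge0}P_{\mathcal N}^{\,j}$. Only $j=0$ contributes, and the residue is $-\int_Mc_m(\mathcal Y^\vee)$. The residue theorem completes the proof. ∎

**Remark 5.3.** Suppose that all $d_a=1$, and put $z_a=c_1(\mathcal U_a)$. Theorem D says that the Hilbert polynomial is obtained from the volume polynomial $\int_M\exp(\sum k_az_a)$ by replacing each $k_a^j/j!$ with $\binom{k_a+w_a+j-1}{j}$. In the chamber associated with a flow polytope, this is the Lidskii formula of Baldoni and Vergne [BV].

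For a non-toric example, take the Grassmannian of rank two quotients $\mathcal Q$ of $\mathbb C^4$. The theorem gives $\chi(\mathcal O(k))=\int c(\mathcal Q^\vee)^{-k-2}$, which equals $1$ for $k=0$ and $6$ for $k=1$.
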